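\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\mean}{mean}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator*{\minimize}{minimize}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\fro}[1]{\|#1\|_{\mathsf F}}
\newcommand{\rms}[1]{\|#1\|_{\mathrm{rms}}}
\def\C{\mathbb C}\def\D{\mathbb D}\def\E{\mathbb E}
\def\mX{\mathbf X}\def\mY{\mathbf Y}\def\mZ{\mathbf Z}\def\mE{\mathbf E}
\def\mT{\mathbf T}\def\mV{\mathbf V}
\def\calA{\mathcal A}\def\calB{\mathcal B}\def\calC{\mathcal C}
\def\calR{\mathcal R}\def\calV{\mathcal V}\def\calW{\mathcal W}
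\def\tF{\widetilde F}

\begin{document}
\title{Stable phase retrieval from a single diffraction pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fourier phase retrieval asks for an image given only the modulus of its Fourier transform. In two or more dimensions almost every image is determined by these data, but the classical uniqueness theorems do not say whether a typical image can be found efficiently under noise of inverse polynomial size. We show that it can. Three linear least squares problems recover every image that obeys an average case incoherence condition, and they amplify arbitrary noise by at most a polynomial factor. Any real or complex image obeys the condition with high probability after a small random perturbation of twenty of its pixels. For Gaussian images a polynomial amplification is shown to be unavoidable.
\end{abstract}

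\section{Introduction}
Our subject is the recovery of an image from one diffraction pattern. Let $\mX^\natural\in\C^{(n_1+1)\times(n_2+1)}$ be an image with $N=(n_1+1)(n_2+1)$ pixels, where $n_1,n_2\ge2$. Its Fourier transform is the restriction to the torus $|z|=|w|=1$ of
\[
P(z,w)=\sum_{a=0}^{n_1}\sum_{b=0}^{n_2}\mX^\natural_{a,b}\,z^aw^b .
\]
With $\zeta_k=\exp(-2\pi i/(2n_k+1))$, the diffraction pattern consists of the fewer than $4N$ intensities
\[
[\calA(\mX^\natural)]_{j,k}=|P(\zeta_1^j,\zeta_2^k)|^2,\qquad 0\le j\le2n_1,\quad 0\le k\le 2n_2 .
\]
The phase retrieval problem reads:
\[
\mbox{\it Find the image }\mX^\natural\mbox{\it\ from }\mY=\calA(\mX^\natural)+\mE .
\]
Here $\mE$ is arbitrary real noise, and $\rms{\mE}$ denotes the root mean square of its entries. The pattern does not change if $\mX^\natural$ is multiplied by a unimodular constant, or replaced by its \emph{twin} $\mX^\dagger_{a,b}=\overline{\mX^\natural_{n_1-a,n_2-b}}$. Errors are therefore measured by
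\[
\dist(\mX,\mX^\natural)=\min_{|\alpha|=1}\min\big\{\fro{\mX-\alpha\mX^\natural},\ \fro{\mX-\alpha\mX^\dagger}\big\}.
\]

In one dimension the problem typically has exponentially many solutions. In two dimensions, Bruck and Sodin \cite{BS} and Hayes \cite{Hayes} showed that the solution is unique for almost every image, because almost every bivariate polynomial is irreducible. This argument is qualitative, and the gap between it and a stable algorithm is a long-standing problem; see \cite{CESV,BBE,FS}. Some images are extremely ill-conditioned \cite{BEGM}, so the question has to be asked for typical ones: \emph{is there a polynomial time algorithm that recovers a typical image from its diffraction pattern and amplifies noise by at most a polynomial factor?} To our knowledge this was open even for independent Gaussian pixels. We give a positive answer, in the stronger sense of smoothed analysis \cite{ST}.

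One lemma of our proof is phrased from the average case viewpoint of Chen, Gao and Wei \cite{CGW} on matrix completion. They consider arrays which, after a Fourier transform in one direction, give a low rank Hankel matrix at each frequency. Since every entry of the array sees all frequencies with the same weight, these Hankel matrices need to be well behaved only on average. In our problem a similar structure is carried by the Fourier coefficients of a quotient $U/P$. Its Vandermonde decompositions can degenerate at individual frequencies, but their average is under control, and this makes division by $P$ stable.

\paragraph{Motivating example from diffraction imaging}
In coherent diffraction imaging a beam is scattered by a small specimen, and a distant detector records the squared modulus of the Fourier transform of the outgoing wave \cite{Miao}. An intense pulse may destroy the specimen, in which case there is only one exposure. The image is usually computed by iterative projection methods such as those in \cite{Fienup}, which have no global convergence guarantee.

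\subsection{Methodology}
Let $\Pi_{m_1,m_2}$ be the space of polynomials of degree at most $m_1$ in $z$ and $m_2$ in $w$. The norm $\|\cdot\|$ of a polynomial, or of a pair of polynomials, is the Euclidean norm of all its coefficients. Subscripts $z,w$ denote derivatives and $\nabla U=(U_z,U_w)$.

Let $Q$ be the polynomial of the twin and put $F=PQ\in\Pi_{2n_1,2n_2}$. On the torus $F=z^{n_1}w^{n_2}|P|^2$. Hence the polynomial $\tF\in\Pi_{2n_1,2n_2}$ with the values $\zeta_1^{jn_1}\zeta_2^{kn_2}\mY_{j,k}$ on the sampling grid, and the mean $\bar y$ of the entries of $\mY$, satisfy
\begin{equation}\label{eq:data}
\|\tF-F\|=\rms{\mE},\qquad \big|\bar y-\fro{\mX^\natural}^2\big|\le\rms{\mE}
\end{equation}
by Parseval's identity. We first look for the Wronskian
\[
J=(J_1,J_2)=Q\nabla P-P\nabla Q\ \in\ \calV:=\Pi_{2n_1-2,\,2n_2}\times\Pi_{2n_1,\,2n_2-2},
\]
where the degree bounds hold because the leading terms cancel. The field $J/F=\nabla\log(P/Q)$ is essentially the gradient of the missing phase. For $G=(g,h)\in\calV$ define
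\[
\calR_F(G)=F(g_w-h_z)-gF_w+hF_z=F^2\big((g/F)_w-(h/F)_z\big).
\]
Direct calculation gives
\begin{equation}\label{eq:identities}
\calR_F(J)=0,\qquad J_1^2+4FP_zQ_z=F_z^2,\qquad 2F\nabla P=(\nabla F+J)P .
\end{equation}
The algorithm imposes these identities one after another:
\begin{align}
&\minimize_{G=(g,h)\in\calV}\ \|\calR_{\tF}(G)\|\quad\text{subject to }\|G\|=1,\label{eq:step1}\\
&\minimize_{t\in\C,\ S\in\Pi_{2n_1-2,2n_2}}\ \|tg^2+\tF S-\tF_z^2\|,\quad\text{and let }\lambda\text{ be a square root of }t,\label{eq:step2}\\
&\minimize_{U\in\Pi_{n_1,n_2}}\ \|2\tF\nabla U-(\nabla\tF+\lambda G)U\|\quad\text{subject to }\|U\|=1.\label{eq:step3}
\end{align}
Its output $\mX^\sharp$ is the coefficient matrix of $\max\{\bar y,0\}^{1/2}\,U$. Any minimizers and either square root may be used. The first and last steps compute a singular vector, and the second is ordinary least squares. Each has $O(N)$ unknowns and equations. The operator $\calR_F$ is due to Ruppert \cite{Ruppert} and Gao \cite{Gao}. Our contribution is the analysis, whose conclusion is that
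\begin{quote}\centering\em
after a random perturbation of size $\sigma$, any image of unit norm is recovered by \eqref{eq:step1}--\eqref{eq:step3}\\ with error at most $\mathrm{poly}(N,1/\sigma)\cdot\rms{\mE}$.
\end{quote}

\paragraph{A special example}
Define the \emph{stability constant} $\Lambda(\mX^\natural)$ as the least $\Lambda\in[0,\infty]$ such that
\begin{equation}\label{eq:Lambda}
\fro{\mX^\natural}\,\dist(\mX,\mX^\natural)\le\Lambda\,\rms{\calA(\mX)-\calA(\mX^\natural)}\quad\text{for all }\mX\in\C^{(n_1+1)\times(n_2+1)}.
\end{equation}
It measures the conditioning of the problem itself, with no reference to an algorithm. For a Gaussian image it grows polynomially.

\begin{theorem}\label{thm:special}
Let $n_1=n_2$ be sufficiently large and let the pixels of $\mX^\natural$ be independent standard complex Gaussian variables. With probability at least $0.9$,
\[
N^{1/4}/40\le\Lambda(\mX^\natural)\le N^{c},
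\]
where $c$ is an absolute constant.
\end{theorem}
The proof is in Appendix~\ref{app:special}. The lower bound shows that a polynomial loss in $N$ cannot be removed from our results. We do not determine the best exponent, and the one produced by our proof is large.

\subsection{Related work}
\paragraph{Uniqueness and conditioning}
Fiddy, Brames and Dainty \cite{FBD} enforce irreducibility by placing a reference point at a corner of the support. Barnett, Epstein, Greengard and Magland \cite{BEGM} exhibit very different images with nearly equal patterns, and explain local ill-conditioning through the geometry of the constraint sets. Efficient recovery is known when the signal is accompanied by a dominant impulse \cite{HES} or by a known holographic reference \cite{holo}. Our perturbation may be polynomially weak, and the algorithm does not know it.

\paragraph{Polynomial factorization}
Lane, Fright and Bates \cite{LFB} and Izraelevitz and Lim \cite{IL} proposed to retrieve the phase by following the complex zero set of $F$. The closest precursor of our method is the work of Ruppert and Gao \cite{Ruppert,Gao}. They identify the kernel of $\calR_F$ by showing that the residues of a closed form are constant on each irreducible component of $\{F=0\}$. Singular values and vectors of this operator were applied to noisy polynomials in \cite{KM,GKMYZ}, and numerical factorization is shown to be locally Lipschitz in \cite{WZ}. These works do not bound the relevant condition numbers by a polynomial in the degree for random inputs. We prove such a bound for $F=PQ$, whose two factors are fully dependent.

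\paragraph{Coded diffraction patterns}
With several randomly masked exposures, convex programming recovers a fixed signal from $O(\log^4N)$ patterns \cite{CLS}. This was reduced to $O(\log^2N)$ in \cite{GKK} and recently to $O(\log N)$ by Huang and Li \cite{HL}; see \cite{CJWX} for stability. These results need no oversampling and no condition on the signal, and their noise bounds are better than ours, but the number of exposures grows with $N$. For one oversampled masked pattern there are uniqueness theorems \cite{Fannjiang}, local convergence results \cite{CF}, and the recent study \cite{Hu}. Our guarantee for one pattern is global and does not require a mask.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and elementary facts. The recovery guarantees are stated in Section~\ref{sec:main}. The deterministic guarantee is proved in Sections~\ref{sec:outline} to \ref{sec:local}, and the probabilistic one in Section~\ref{sec:random}.

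\section{Notation and Preliminaries}\label{sec:prelim}
The letter $c$ denotes positive absolute constants that may change from line to line. We set $\Pi_{m_1,m_2}=\{0\}$ if an index is negative. All polynomials below have $m_1\le4n_1$ and $m_2\le4n_2$. Let $\D$ and $\D_+$ be the closed discs about $0$ of radii $1$ and $1+1/N$. On $\C^2$, $|\cdot|$ is the maximum norm and $\nu$ is Lebesgue measure scaled so that $\nu(\D^2)=1$.

Put $L=4000N^3$. Our polynomials have at most $16N$ monomials, each of modulus at most $e^4$ on $\D_+^2$. Therefore
\begin{equation}\label{eq:L}
U\text{ and its derivatives of order at most two are bounded by }L\|U\|\text{ on }\D_+^2 .
\end{equation}
As $\|U\|$ is also the $L^2$ norm on the torus, we have $\|UW\|\le L\|U\|\|W\|$ and $\|U_z\|,\|U_w\|\le L\|U\|$.

For $U\in\Pi_{m_1,m_2}$ and $\kappa\in\{0,1\}^2$, the \emph{flip} $U^\kappa$ reverses the coefficients in each direction $k$ with $\kappa_k=1$. For example, $U^{(1,0)}(z,w)=z^{m_1}U(1/z,w)$. Flips depend on the space in which $U$ is regarded. They preserve norms, and $(UW)^\kappa=U^\kappa W^\kappa$ when the degree bounds are added. We write $U^\kappa_z$ for $(U^\kappa)_z$.

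The surface $\mathbb{CP}^1\times\mathbb{CP}^1$ has four charts with coordinates $(z^{\pm1},w^{\pm1})$, indexed by $\kappa$, and it is covered by the four copies of $\D^2$ in these charts. If one point has coordinates $p\in\D_+^2$ in chart $\kappa$ and $p'$ in chart $\kappa'$, then
\begin{equation}\label{eq:chart}
|U^\kappa(p)|\le e^4|U^{\kappa'}(p')| .
\end{equation}
The equations $P^\kappa=0$ define a compact curve $\Gamma_P$ in this surface. We measure a polynomial on the curve by the seminorm
\[
|U|_P=\max\big\{|U^\kappa(p)|:\ \kappa\in\{0,1\}^2,\ p\in\D^2,\ P^\kappa(p)=0\big\}.
\]
Clearly $|U|_P\le L\|U\|$ and $|PW|_P=0$. Regarding $U$ in a larger space multiplies its flips by monomials, and so does not increase $|U|_P$. The seminorm $|\cdot|_Q$ is defined in the same way.

For $G=(g,h)\in\calV$ put $G^\kappa=((-1)^{\kappa_1}g^\kappa,(-1)^{\kappa_2}h^\kappa)$ and $|G|_P=\max\{|g|_P,|h|_P\}$. For $A,B\in\Pi_{n_1,n_2}$ put $\calW(A,B)=B\nabla A-A\nabla B\in\calV$, so that $J=\calW(P,Q)$.

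\begin{lemma}\label{lem:flip}
We have $\calW(A,B)^\kappa=\calW(A^\kappa,B^\kappa)$ and $\|\calR_{F^\kappa}(G^\kappa)\|=\|\calR_F(G)\|$.
\end{lemma}
\begin{proof}
It suffices to take $\kappa=(1,0)$. The first claim is the chain rule applied to $\calW(A,B)=B^2\nabla(A/B)$. For the second, $G^\kappa/F^\kappa$ at $(z,w)$ has the components $-z^{-2}(g/F)(1/z,w)$ and $(h/F)(1/z,w)$. Hence $\calR_{F^\kappa}(G^\kappa)(z,w)=-z^{4n_1-2}\calR_F(G)(1/z,w)$.
\end{proof}

We also need a classical fact about smooth curves.
\begin{lemma}\label{lem:connected}
Suppose that for each $\kappa$, $P^\kappa$ and $\nabla P^\kappa$ have no common zero in $\D^2$. Then $\Gamma_P$ is connected. No slice $P^\kappa(\cdot,w)$ vanishes identically, and for all but finitely many $w$ it has $n_1$ simple roots. The same holds with the variables exchanged.
\end{lemma}
\begin{proof}
Suppose the bihomogeneous form of $P$ has a factorization into nonconstant forms of bidegrees $(a_1,a_2)$ and $(b_1,b_2)$. Their intersection number $a_1b_2+a_2b_1$ is positive because $n_1,n_2>0$. So they have a common zero, at which $P^\kappa$ and $\nabla P^\kappa$ vanish, a contradiction. The form is thus irreducible, and an irreducible complex variety is connected in the Euclidean topology \cite[Chapter VII]{Shaf}. Irreducibility also shows that $P^\kappa$ has no factor $w-w_0$, and has degree $n_1$ in $z$ with nonzero discriminant.
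\end{proof}

\section{Main results}\label{sec:main}
\subsection{Stable recovery guarantee}
The algorithm can fail if $P$ factors, or if $P$ and $Q$ coincide. The next definition keeps the image away from both situations.

\begin{definition}[Average Case Incoherence]\label{def:inc}
An image with $\fro{\mX^\natural}=1$ is incoherent with parameter $\mu\ge1$ if, for every $\kappa\in\{0,1\}^2$,
\begin{equation}\label{eq:inc}
\int_{\D^2}\frac{d\nu}{(|P^\kappa|+|P^\kappa_z|+|P^\kappa_w|)^{17/4}}\le\mu\qquad\text{and}\qquad
\int_{\D^2}\frac{d\nu}{(|P^\kappa|+|Q^\kappa|)^{9/4}}\le\mu .
\end{equation}
A general nonzero image is incoherent with parameter $\mu$ if its normalization is.
\end{definition}

A worst case version, with suprema in place of integrals, would hold for no image at all, since the curves $\Gamma_P$ and $\Gamma_Q$ always meet. The definition is invariant under flips and transposition. It is also symmetric in $P$ and $Q$, because $Q(p)=\overline{P^{(1,1)}(\bar p)}$. Every consequence of \eqref{eq:inc} may therefore be used in any chart, with the variables exchanged, or with $P$ and $Q$ exchanged.

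From now on, $A\preceq B$ and $B\succeq A$ mean that $A\le(N\mu)^cB$ for an absolute constant $c$. Since $N\mu\ge9$, this notation absorbs constant factors and fixed powers of $L$. The following consequences of incoherence are proved in Appendix~\ref{app:basic}.

\begin{lemma}\label{lem:basic}
Let $\mX^\natural$ have unit norm and be incoherent with parameter $\mu$.
\begin{enumerate}
\item[(i)] There is $\gamma\in(0,1]$ with $\gamma\succeq1$ such that $|P^\kappa|+|P_z^\kappa|+|P_w^\kappa|\ge\gamma$ on $\D^2$ for all $\kappa$.
\item[(ii)] The first and last rows and columns of $\mX^\natural$ have Euclidean norm $\succeq1$.
\item[(iii)] $\|S\|\preceq\|PS\|$ for every $S\in\Pi_{3n_1,3n_2}$.
\end{enumerate}
\end{lemma}

Our first main result is deterministic.

\begin{theorem}\label{thm:main}
Suppose $\mX^\natural$ is incoherent with parameter $\mu$. For every noise matrix $\mE$, every output of \eqref{eq:step1}--\eqref{eq:step3} satisfies
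\[
\dist(\mX^\sharp,\mX^\natural)\le(N\mu)^c\,\frac{\rms{\mE}}{\fro{\mX^\natural}} .
\]
Moreover $\Lambda(\mX^\natural)\le(N\mu)^c$.
\end{theorem}

The second shows that very little randomness produces incoherence. Let $\calC$ consist of the pixels $(0,0)$, $(1,0)$, $(2,0)$, $(0,1)$, $(0,2)$ and their mirror images at the other three corners, so that $|\calC|\le20$.

\begin{theorem}\label{thm:random}
Fix an arbitrary complex image. Obtain $\mX^\natural$ from it by adding to the pixels $(a,b)\in\calC$ independent real random variables $\xi_{a,b}$ whose densities are bounded by $1/\sigma$. For every $\delta\in(0,1)$, with probability at least $1-\delta$, $\mX^\natural$ is incoherent with parameter $\mu=c\,\delta^{-1}(1+\fro{\mX^\natural}/\sigma)^5$. On this event, simultaneously for all $\mE$,
\begin{equation}\label{eq:smoothed}
\dist(\mX^\sharp,\mX^\natural)\le\left(\frac N\delta\Big(1+\frac{\fro{\mX^\natural}}\sigma\Big)\right)^{c}\frac{\rms{\mE}}{\fro{\mX^\natural}} .
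\end{equation}
\end{theorem}

\begin{remark}\label{rem:models}
By conditioning on the remaining randomness, Theorem~\ref{thm:random} covers real or complex Gaussian perturbations of all pixels. It also covers nonnegative images with independent pixels uniform on $[0,1]$. Finally, it covers a fixed object multiplied by one standard complex Gaussian mask, provided the object has modulus at least $\sigma$ on $\calC$; here $\mX^\natural$ is the masked object. In each case the noise may depend on the image, and the algorithm uses none of $\mu$, $\sigma$ and $\rms{\mE}$.
\end{remark}

\begin{remark}
Exact arithmetic is not needed. For an image of unit norm, the proof is unchanged if each of \eqref{eq:step1}--\eqref{eq:step3} is solved to within $\eta'$ of its minimum and the square roots are computed to within $\eta'$, provided $\rms{\mE}$ is replaced by $\rms{\mE}+\eta'$. Standard linear algebra achieves this in time polynomial in the input length and $\log(1/\eta')$.
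\end{remark}

\subsection{Extension to higher dimension}
Arrays of higher order reduce to images, as we now show for order three. Let $\mX^\natural\in\C^{(n_1+1)\times(n_2+1)\times(n_3+1)}$ have $N$ entries, with all $n_k\ge2$. Define $P(z,w,u)$, the twin, the diffraction pattern, $F$ and $\tF$ as before. The substitution $u=w^{n_2+1}$ unfolds the array into an image with column index $b+(n_2+1)k$, and it sends the twin of the array to the twin of that image. So $F(z,w,w^{n_2+1})$ is the product $PQ$ for the unfolded image.

An integer has at most two representations $b+(n_2+1)k$ with $0\le b\le2n_2$. The substitution therefore increases $\|\tF-F\|$ by a factor of at most $\sqrt2$, and Theorem~\ref{thm:random} gives the following.

\begin{theorem}
Obtain $\mX^\natural$ from a fixed array of order three by adding to its entries independent real variables with densities bounded by $1/\sigma$. Apply \eqref{eq:step1}--\eqref{eq:step3} to $\tF(z,w,w^{n_2+1})$ and fold the output back. With probability at least $1-\delta$, \eqref{eq:smoothed} holds for all $\mE$.
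\end{theorem}

\section{Proof outline of Theorem \ref{thm:main}}\label{sec:outline}
Multiplying $\mY$ by $s^2$, with $s>0$, multiplies the possible outputs by $s$. In Sections~\ref{sec:outline} to \ref{sec:local} we therefore assume $\|P\|=\|Q\|=1$ together with \eqref{eq:inc}. We first reduce the theorem to three inequalities for noiseless operators. These are then derived from three lemmas about the curve $\Gamma_P$.

\subsection{Sufficient conditions for stable recovery}
\begin{lemma}\label{lem:sufficient}
Suppose that for all $G\in\calV$, $t\in\C$, $S\in\Pi_{2n_1-2,2n_2}$ and $U\in\Pi_{n_1,n_2}$,
\begin{align}
\min_{\alpha\in\C}\|G-\alpha J\|&\preceq\|\calR_F(G)\|,\label{eq:gap1}\\
|t|+\|S\|&\preceq\|tJ_1^2+FS\|,\label{eq:gap2}\\
\min_{\alpha\in\C}\|U-\alpha P\|&\preceq\|2F\nabla U-(\nabla F+J)U\|,\label{eq:gap3}
\end{align}
and that \eqref{eq:gap3} also holds with $(Q,-J)$ in place of $(P,J)$. Then $\dist(\mX^\sharp,\mX^\natural)\preceq\eta:=\rms{\mE}$.
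\end{lemma}
\begin{proof}
By \eqref{eq:data} the error is always at most $1+\sqrt{1+\eta}\le2+\eta$. We may thus assume $\eta\le(N\mu)^{-c_0}$ for an absolute constant $c_0$ as large as we wish. Write $A\approx B$ for $\|A-B\|\preceq\eta$. We have $\|J\|\preceq1$ by \eqref{eq:L}, and $\|J\|\succeq1$ by \eqref{eq:gap2} with $t=1$ and $S=0$.

The operators $\calR_{\tF}$ and $\calR_F$ differ by $\preceq\eta$ in norm, and $\calR_F(J)=0$. Comparing the minimizer $G$ of \eqref{eq:step1} with $J/\|J\|$ gives $\calR_F(G)\approx0$. By \eqref{eq:gap1}, $G\approx\alpha J$ for some $\alpha$. Since $\|G\|=1$, we have $1\preceq|\alpha|\preceq1$.

The map $\calB(t,S)=tg^2+\tF S$ differs by $\preceq\eta$ from $(t,S)\mapsto t\alpha^2J_1^2+FS$. By \eqref{eq:gap2} its least singular value is $\succeq1$. By \eqref{eq:identities}, $\calB(\alpha^{-2},4P_zQ_z)\approx\tF_z^2$. The minimizer of \eqref{eq:step2} has no larger residual, so $t\approx\alpha^{-2}$. Thus $(\lambda\alpha-1)(\lambda\alpha+1)\approx0$. One of the two factors has modulus at least one, whence $\lambda G\approx J$ or $\lambda G\approx-J$.

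In the first case the operator in \eqref{eq:step3} differs by $\preceq\eta$ from the operator in \eqref{eq:gap3}, which annihilates $P$. As in the first step, $U\approx\beta P$ for some $\beta$, and then $|\beta|\approx1$. Since $\bar y\approx1$, we get $\mX^\sharp\approx(\beta/|\beta|)\mX^\natural$. In the second case the same argument yields the twin.
\end{proof}

\subsection{Validating the conditions and completing the proof}
The following lemmas are proved in Sections~\ref{sec:division} and \ref{sec:local}. The first says that a polynomial which is small on the curve is close to a multiple of $P$.

\begin{lemma}\label{lem:division}
For every $U\in\Pi_{m_1,m_2}$ there is $W\in\Pi_{m_1-n_1,m_2-n_2}$ such that $\|U-PW\|\preceq|U|_P$. In particular, $\|U\|\preceq|U|_P$ if $m_1<n_1$ or $m_2<n_2$.
\end{lemma}
\begin{lemma}\label{lem:cancel}
If $U\in\Pi_{m_1,m_2}$ with $m_1\le3n_1$ and $m_2\le3n_2$, then $|U|_P\preceq|QU|_P$.
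\end{lemma}
\begin{lemma}\label{lem:residue}
For every $G\in\calV$ there is $\alpha\in\C$ such that $|G-\alpha J|_P\preceq\|\calR_F(G)\|$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We check the hypotheses of Lemma~\ref{lem:sufficient}.

\paragraph{Validating \eqref{eq:gap1}}
Let $\varepsilon=\|\calR_F(G)\|$. Subtracting a multiple of $J$ from $G$ does not change $\varepsilon$. By Lemma~\ref{lem:residue}, applied to $P$ and then to $Q$, we may assume that
\[
|G|_P\preceq\varepsilon\quad\text{and}\quad|G-\beta J|_Q\preceq\varepsilon\quad\text{for some }\beta\in\C .
\]
Lemma~\ref{lem:division} gives $W\in\Pi_{n_1-2,n_2}$ with $\|g-PW\|\preceq\varepsilon$. Hence $|PW-\beta J_1|_Q\preceq\varepsilon$, and this remains true in the larger space $\Pi_{2n_1-1,2n_2}$. In that space
\[
PW-\beta J_1=P(W+\beta Q_z)-\beta P_zQ,\qquad |P_zQ|_Q=0 .
\]
Since $W+\beta Q_z\in\Pi_{n_1-1,n_2}$, Lemmas~\ref{lem:division} and \ref{lem:cancel} with $P$ and $Q$ exchanged give
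\[
\|W+\beta Q_z\|\preceq|W+\beta Q_z|_Q\preceq|P(W+\beta Q_z)|_Q\preceq\varepsilon .
\]
The coefficient of $z^{n_1-1}$ in $W+\beta Q_z$ is $n_1\beta$ times the polynomial formed from the last row of the twin. By Lemma~\ref{lem:basic}(ii), $|\beta|\preceq\varepsilon$. It follows that $\|W\|\preceq\varepsilon$ and $\|g\|\preceq\varepsilon$. Exchanging the variables gives $\|h\|\preceq\varepsilon$.

\paragraph{Validating \eqref{eq:gap2}}
Regard $J_1=P_zQ-PQ_z$ in $\Pi_{2n_1-1,2n_2}$ and $P_z$ in $\Pi_{n_1-1,n_2}$. Lemmas~\ref{lem:cancel}, \ref{lem:division} and \ref{lem:basic}(ii) give, in this order,
\[
|J_1|_P=|P_zQ|_P\succeq|P_z|_P\succeq\|P_z\|\succeq1 .
\]
Let $\varepsilon=\|tJ_1^2+FS\|$. In $\Pi_{4n_1-2,4n_2}$ we have $|t|\,|J_1|_P^2=|tJ_1^2+FS|_P\le L\varepsilon$, so $|t|\preceq\varepsilon$. Then $\|PQS\|\preceq\varepsilon$, and two applications of Lemma~\ref{lem:basic}(iii) give $\|S\|\preceq\varepsilon$.

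\paragraph{Validating \eqref{eq:gap3}}
Because $\nabla F+J=2Q\nabla P$, the right side of \eqref{eq:gap3} is $\varepsilon=\|2Q\,\calW(U,P)\|$. By Lemmas~\ref{lem:basic}(iii) and \ref{lem:flip}, $\|\calW(U^\kappa,P^\kappa)\|\preceq\varepsilon$ for all $\kappa$. At a zero $p\in\D^2$ of $P^\kappa$ this pair equals $-U^\kappa(p)\nabla P^\kappa(p)$, and $|\nabla P^\kappa(p)|\ge\gamma/2$. Hence $|U|_P\preceq\varepsilon$. Now Lemma~\ref{lem:division} gives \eqref{eq:gap3}, since its quotient $W$ is a constant. The version with $(Q,-J)$ follows by symmetry.

\medskip
This proves the error bound. To bound $\Lambda$, let $\mX$ be any image, with associated polynomials $P',Q'$ and Wronskian $J'$. Suppose $J'\ne0$ and run the algorithm on $\mY=\calA(\mX)$. By \eqref{eq:identities}, the choices
\[
G=J'/\|J'\|,\qquad \lambda=\|J'\|,\qquad S=4P'_zQ'_z,\qquad U=P'/\|P'\|
\]
make all three residuals zero. So $\mX$ is a possible output, and the error bound gives \eqref{eq:Lambda} for this $\mX$ with $\Lambda=(N\mu)^c$. Images with $J'\ne0$ are dense and both sides of \eqref{eq:Lambda} are continuous, so it holds for all $\mX$.
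\end{proof}

\section{Proof of Lemma \ref{lem:division}}\label{sec:division}
Here we work in the Fourier domain. Fixing $w$ amounts to fixing a frequency in the second direction, and the roots of $P(\cdot,w)$ will be the nodes of a Vandermonde decomposition. The sensitivity of that decomposition is measured by
\[
\ell_1(w)=\sum_{\kappa\in\{(0,0),(1,0)\}}\ \sum_{z\in\D:\ P^\kappa(z,w)=0}\frac1{|P^\kappa_z(z,w)|}.
\]
Define $\ell_2(z)$ in the same way with the variables exchanged. The function $\ell_1$ blows up wherever two nodes collide, and our assumptions do not keep such points away from the unit circle. Its average, however, is bounded.

\begin{lemma}\label{lem:average}
There are radii $\varrho_1,\varrho_2\in[1-1/N,1]$ such that $1/P$ is integrable on the torus $\{|z|=\varrho_1,\ |w|=\varrho_2\}$ and
\[
\mean_{|w|=\varrho_2}\ell_1(w)\preceq1,\qquad\mean_{|z|=\varrho_1}\ell_2(z)\preceq1 .
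\]
\end{lemma}
\begin{proof}
Let $dA$ denote planar area. We claim that
\begin{equation}\label{eq:area}
\int_\D\ \sum_{z\in\D:\ P(z,w)=0}\frac{dA(w)}{|P_z(z,w)|^2}\le\frac{4\pi(n_1+n_2)}{\gamma^2}.
\end{equation}
There are at most $n_1$ zeros for each $w$, so those with $|P_z|\ge\gamma/2$ contribute at most $4\pi n_1/\gamma^2$. At the other zeros $|P_w|\ge\gamma/2$, by Lemma~\ref{lem:basic}(i). By Lemma~\ref{lem:connected}, away from finitely many points the curve is locally a graph over each coordinate, with $|dw/dz|=|P_z/P_w|$. Thus $dA(w)/|P_z|^2=dA(z)/|P_w|^2$ on the curve. There are at most $n_2$ zeros for each $z$, so the remaining contribution is at most $4\pi n_2/\gamma^2$. This proves \eqref{eq:area}.

The same bound holds for all flips and with the variables exchanged. Since $x\le1+x^2$, the integrals of $\ell_1$ and $\ell_2$ over $\D$ are $\preceq1$. By Markov's inequality, each of the two asserted bounds holds for a set of radii of positive measure in $[1-1/N,1]$. Finally, $1/P$ is integrable on $\D^2$, because $P$ is one of a pair of holomorphic coordinates near each of its zeros there. By Fubini's theorem it is integrable on almost every torus in $\D^2$.
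\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:division}]
On the torus of Lemma~\ref{lem:average}, define the array $\mZ$ of Fourier coefficients of $U/P$, and its transform $\widehat\mZ$ in the second direction, by
\begin{equation}\label{eq:Z}
\widehat\mZ_a(w)=\mean_{|z|=\varrho_1}\frac{U(z,w)}{P(z,w)}z^{-a},\qquad
\mZ_{a,b}=\mean_{|w|=\varrho_2}\widehat\mZ_a(w)\,w^{-b},\qquad a,b\in\mathbb Z .
\end{equation}
Let $\Omega=\{(a,b):0\le a\le m_1-n_1,\ 0\le b\le m_2-n_2\}$, which may be empty. We will show that
\begin{equation}\label{eq:outside}
|\mZ_{a,b}|\preceq|U|_P\qquad\text{whenever }(a,b)\notin\Omega\text{ and }|a|,|b|\le4N .
\end{equation}
By symmetry it is enough to treat $a<0$ and $a>m_1-n_1$.

For almost every $w$ with $|w|=\varrho_2$, the slice $P(\cdot,w)$ has $n_1$ simple roots $z_j$. None lies on $|z|=\varrho_1$, by integrability. Put $d_j=U(z_j,w)/P_z(z_j,w)$. The residue theorem gives
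\begin{equation}\label{eq:vandermonde}
\widehat\mZ_a(w)=\sum_{|z_j|<\varrho_1}d_jz_j^{-a-1}\quad(a<0),\qquad
\widehat\mZ_a(w)=-\sum_{|z_j|>\varrho_1}d_jz_j^{-a-1}\quad(a>m_1-n_1).
\end{equation}
In the second formula there is no residue at infinity, because $z^{-a-1}U/P=O(|z|^{-2})$. Thus, at almost every frequency, both tails of $\widehat\mZ$ generate Hankel matrices of rank at most $n_1$. For instance, $[\widehat\mZ_{-1-k-l}(w)]_{k,l\ge0}=\mV\diag(d_j)\mV^{\mathsf T}$ with $\mV=[z_j^k]$, where $j$ runs over the inner roots.

We bound the terms of \eqref{eq:vandermonde}. If $|z_j|\le1$, the power of $z_j$ that occurs has modulus at most $(1-1/N)^{-4N-1}\le c$, so the term is at most $c|U|_P/|P_z(z_j,w)|$. If $|z_j|>1$, take $\kappa=(1,0)$. Then
\[
U(z_j,w)=z_j^{m_1}U^\kappa(1/z_j,w),\qquad P_z(z_j,w)=-z_j^{n_1-2}P_z^\kappa(1/z_j,w).
\]
Such a root occurs only when $a\ge m_1-n_1+1$, so
\[
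|d_jz_j^{-a-1}|=|z_j|^{m_1-n_1+1-a}\,\frac{|U^\kappa(1/z_j,w)|}{|P_z^\kappa(1/z_j,w)|}\le\frac{|U|_P}{|P^\kappa_z(1/z_j,w)|}.
\]
Summing over $j$ gives $|\widehat\mZ_a(w)|\le c\,\ell_1(w)|U|_P$. In \eqref{eq:Z} every frequency carries the same weight $|w^{-b}|=\varrho_2^{-b}\le c$. Only the mean of $\ell_1$ enters, and Lemma~\ref{lem:average} yields \eqref{eq:outside}.

Now set $W=\sum_{(a,b)\in\Omega}\mZ_{a,b}z^aw^b$. Taking Fourier coefficients in $U=P\cdot(U/P)$ shows that the coefficient of $z^aw^b$ in $U-PW\in\Pi_{m_1,m_2}$ is
\[
\sum_{j,k:\ (a-j,\,b-k)\notin\Omega}\mX^\natural_{j,k}\,\mZ_{a-j,\,b-k}.
\]
There are at most $16N$ coefficients, each with at most $N$ terms to which \eqref{eq:outside} applies. Hence $\|U-PW\|\preceq|U|_P$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:cancel} and \ref{lem:residue}}\label{sec:local}
Both proofs require dividing by $Q$ on $\Gamma_P$, where $Q$ has zeros. We therefore surround every point of the curve by a loop on which $Q$ is not small. Put $r=\gamma/(80L)$, so that $r\succeq1$.

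\begin{lemma}\label{lem:disc}
Fix a chart, omit the superscript $\kappa$, and let $p=(z_0,w_0)\in\D^2$ be a zero of $P$. After exchanging the variables if necessary, there is a map $\chi(t)=(\varphi(w_0+rt),\,w_0+rt)$, holomorphic near $\D$, with $\chi(0)=p$, $\chi(\D)\subset\D_+^2$ and $P\circ\chi=0$, that has the following properties.
\begin{enumerate}
\item[(i)] For $t\in\D$, $|\chi(t)-p|\le2r|t|$ and $|P_z(\chi(t))|\ge\gamma/4$. Every zero of $P$ within distance $r/2$ of $p$ is $\chi(t)$ for some $|t|\le1/2$.
\item[(ii)] $|Q(\chi(t_0))|\succeq1$ for some $|t_0|\le1/100$.
\item[(iii)] There is $s\in[1/2,3/4]$ such that $|Q(\chi(t))|\succeq1$ for all $|t|=s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $D:=|P_z(p)|\ge|P_w(p)|$, so that $D\ge\gamma/2$. The box $\{|z-z_0|\le4r,\ |w-w_0|\le r\}$ lies in $\D_+^2$. On it, $P_z$ and $P_w$ differ from their values at $p$ by at most $5Lr\le D/8$. For $|z-z_0|=4r$ and $|w-w_0|\le r$ we get
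\[
|P(z,w)-P_z(p)(z-z_0)|\le Dr+5Dr/8<4Dr .
\]
By Rouch\'e's theorem, $P(\cdot,w)$ has exactly one zero $\varphi(w)$ in $|z-z_0|\le4r$. By the implicit function theorem $\varphi$ is holomorphic, and $|\varphi'|=|P_w/P_z|\le9/7$. This gives (i).

For (ii), split $\D_+^2$ into four parts according to which coordinates exceed one in modulus, and invert those coordinates. Passing to the corresponding flips does not increase $|P|+|Q|$, and each inversion changes area by a factor less than two. So \eqref{eq:inc} gives
\[
\int_{\D_+^2}(|P|+|Q|)^{-9/4}\,d\nu\le9\mu .
\]
Suppose $0<\tau\le r$ and $|Q\circ\chi|\le\tau$ on $|t|\le1/100$. The tube
\[
\{(\varphi(w)+u,\,w):\ |w-w_0|\le r/100,\ |u|\le\tau/L\}
\]
lies in the box and has measure $(r\tau/(100L))^2$. On it $|P|+|Q|\le3\tau$. Hence $(r\tau/(100L))^2(3\tau)^{-9/4}\le9\mu$, which forces $\tau\succeq1$ and proves (ii). Part (iii) follows from (ii) and Lemma~\ref{lem:minmod}, applied to $Q\circ\chi/L$.
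\end{proof}

\subsection{Proof of Lemma \ref{lem:cancel}}
\begin{proof}
Let $p\in\D^2$ be a zero of $P^\kappa$, and take $\chi$ and $s$ from Lemma~\ref{lem:disc}. By the maximum principle, part (iii) of that lemma, and \eqref{eq:chart},
\[
|U^\kappa(p)|\le\max_{|t|=s}|U^\kappa(\chi(t))|\preceq\max_{|t|=s}|(QU)^\kappa(\chi(t))|\le e^4|QU|_P .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:residue}}
This is a quantitative form of the residue argument in \cite{Ruppert,Gao}.
\begin{proof}
Let $\varepsilon=\|\calR_F(G)\|$. We first show that for every $\kappa$ and every zero $p\in\D^2$ of $P^\kappa$ there is $\alpha_p\in\C$ such that
\begin{equation}\label{eq:local}
|(G-\alpha_pJ)^\kappa|\preceq\varepsilon\quad\text{at all zeros of $P^\kappa$ within distance $r/2$ of }p .
\end{equation}
By Lemma~\ref{lem:flip} we may work in chart $\kappa$ and omit the superscript. Write $R=\calR_F(G)$, and take $\varphi$, $\chi$ and $s$ from Lemma~\ref{lem:disc}. On the curve $J=\nabla F=Q\nabla P$. Hence $|F_z|\succeq1$ on the loop $\chi(\{|t|=s\})$.

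For $w$ near the circle $|w-w_0|=rs$, the point $\varphi(w)$ is a simple zero of $F(\cdot,w)$. Put
\[
\rho(w)=\Res_{z=\varphi(w)}\frac gF=\frac g{F_z}(\varphi(w),w).
\]
Locally in $w$, this residue is an integral over a fixed small circle in the $z$-plane, and we may differentiate under the integral. We have $(g/F)_w=R/F^2+(h/F)_z$, and the last term has no residue. Therefore
\[
\rho'(w)=\Res_{z=\varphi(w)}\frac R{F^2}=\frac{R_zF_z-RF_{zz}}{F_z^3}(\varphi(w),w).
\]
By \eqref{eq:L}, $|\rho'|\preceq\varepsilon$ on the circle $|w-w_0|=rs$. Let $\alpha_p$ be the value of $\rho$ at any point of this circle. Then $|\rho-\alpha_p|\preceq\varepsilon$ on the circle, so $|g-\alpha_pF_z|\preceq\varepsilon$ on the loop. On the curve $R=hF_z-gF_w$, that is,
\[
(h-\alpha_pF_w)F_z=R+(g-\alpha_pF_z)F_w .
\]
Hence also $|h-\alpha_pF_w|\preceq\varepsilon$ on the loop. The components of $(G-\alpha_pJ)\circ\chi$ are holomorphic, so these bounds extend to $|t|\le s$ by the maximum principle. Lemma~\ref{lem:disc}(i) now gives \eqref{eq:local}.

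It remains to compare the constants $\alpha_p$. Cover each of the four copies of $\D^2$ by $O(r^{-4})\preceq1$ closed subsets of diameter at most $r/100$, called cells. Keep those that meet $\Gamma_P$, and choose a point of $\Gamma_P$ in each. Call two cells adjacent if they share a point of $\Gamma_P$. The cells form a finite closed cover of a connected set, by Lemma~\ref{lem:connected}, so the adjacency graph is connected.

Consider adjacent cells in charts $\kappa$ and $\kappa'$, with chosen points $p$ and $p'$ and a common point $x$. Let $y=\chi(t_0)$ be the point given by Lemma~\ref{lem:disc}(ii) for $p$. In chart $\kappa$ it is within $2r/100$ of $p$ and within $3r/100$ of $x$. A coordinate that is inverted between the two charts has modulus one at $x$. So in chart $\kappa'$ the point $y$ is within $6r/100$ of $x$ and within $7r/100$ of $p'$. Thus \eqref{eq:local} applies at $y$ for both cells, and \eqref{eq:chart} gives
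\[
|\alpha_p-\alpha_{p'}|\,|J^\kappa(y)|\preceq\varepsilon .
\]
Since $|J^\kappa(y)|=|Q^\kappa(y)|\,|\nabla P^\kappa(y)|\succeq1$, we obtain $|\alpha_p-\alpha_{p'}|\preceq\varepsilon$.

Any two cells are joined by a path of length $\preceq1$ in the graph. Hence all the constants are within $\preceq\varepsilon$ of a single $\alpha$. Together with \eqref{eq:local} and $|J|_P\preceq1$, this yields $|G-\alpha J|_P\preceq\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm:random}}\label{sec:random}
Because \eqref{eq:inc} involves only averages, small ball estimates at a single point are enough.
\begin{proof}
Rescale so that $\sigma=1$. In this proof $P$ and $Q$ belong to the unnormalized image. We claim that for all $\tau>0$,
\begin{align}
\E\,\nu\{p\in\D^2:\ |P|+|P_z|+|P_w|\le\tau\}&\le c\,\tau^{9/2},\label{eq:ball1}\\
\E\,\nu\{p\in\D^2:\ |P|+|Q|\le\tau\}&\le c\,\tau^{7/3}.\label{eq:ball2}
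\end{align}
The model is invariant under flips, so the same bounds then hold in every chart. As $9/2>17/4$ and $7/3>9/4$, integration in $\tau$ shows that the eight integrals in \eqref{eq:inc}, formed with the unnormalized image, have total expectation at most $c$. With probability at least $1-\delta$ they are all at most $c/\delta$. Normalization multiplies them by $\fro{\mX^\natural}^{17/4}$ or $\fro{\mX^\natural}^{9/4}$. This gives the stated $\mu$, and \eqref{eq:smoothed} follows from Theorem~\ref{thm:main}.

\paragraph{Validating \eqref{eq:ball1}}
Fix $(z,w)$ and condition on all variables except $\xi_{2,0},\xi_{0,2},\xi_{1,0},\xi_{0,1},\xi_{0,0}$. Consider the five quantities
\[
\im P_z,\qquad\im P_w,\qquad\re P_z,\qquad\re P_w,\qquad\re P .
\]
The $k$th of them is an affine function of the first $k$ variables only. Its slope in the $k$th variable is $2\im z$, $2\im w$, $1$, $1$, $1$, respectively. Revealing the variables in order gives
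\[
\Pr\{|P|+|P_z|+|P_w|\le\tau\}\le(2\tau)^3\min\Big\{1,\frac\tau{|\im z|}\Big\}\min\Big\{1,\frac\tau{|\im w|}\Big\}\le\frac{8\tau^{9/2}}{|\im z\,\im w|^{3/4}} .
\]
Integration over $\D^2$ proves \eqref{eq:ball1}.

\paragraph{Validating \eqref{eq:ball2}}
Fix $(z,w)\in\D^2$ with $zw\ne0$ and put $m=z^{n_1}w^{n_2}$. Condition on all variables except $\xi_{0,0},\xi_{1,0},\xi_{n_1,n_2}$. Up to additive constants,
\[
Q=\xi_{n_1,n_2}+m\,\xi_{0,0}+\frac mz\,\xi_{1,0},\qquad P-mQ=\phi_1\xi_{0,0}+\phi_2\xi_{1,0},
\]
where $\phi_1=1-m^2$ and $\phi_2=z-m^2/z$. The second expression is a real linear map from $\mathbb R^2$ to $\C$ with determinant $\Delta=\im(\bar\phi_1\phi_2)$. If $|P|+|Q|\le\tau$, then $|P-mQ|\le\tau$ and $|\re Q|\le\tau$. Revealing $\xi_{n_1,n_2}$ last, we find
\begin{equation}\label{eq:point}
\Pr\{|P|+|Q|\le\tau\}\le2\tau\min\Big\{\frac{2\tau}{|\phi_1|},\frac{\pi\tau^2}{|\Delta|}\Big\}\le c\,\tau^{7/3}|\phi_1|^{-2/3}|\Delta|^{-1/3}.
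\end{equation}
Write $z=xe^{i\theta}$ and $m^2=ue^{i\psi}$, where $x=|z|$ and $u=|m|^2\le x^2|w|^2$. Then $|\phi_1|\ge1-|w|^2$ and
\[
\Delta=\Big(x-\frac{u^2}x\Big)\sin\theta-u\Big(\frac1x-x\Big)\sin(\psi-\theta),\qquad x-\frac{u^2}x\ge x-x^3 .
\]
We have $\psi=2n_1\theta+2n_2\arg w$. So under $\nu$, given $|z|$ and $|w|$, the angles $\theta$ and $\psi-\theta$ are independent and uniform. Moreover $\int_0^{2\pi}|\sin\theta-v|^{-1/3}d\theta\le c$ for all real $v$, since the set $\{\theta:|\sin\theta-v|\le y\}$ has length $O(\sqrt y)$. Consequently
\[
\int_{\D^2}|\phi_1|^{-2/3}|\Delta|^{-1/3}d\nu\le c\int_{\D^2}(1-|w|^2)^{-2/3}(|z|-|z|^3)^{-1/3}d\nu\le c .
\]
Integrating \eqref{eq:point} proves \eqref{eq:ball2}.
\end{proof}

\appendix
\section*{Appendix}
\section{Proof of Theorem \ref{thm:special}}\label{app:special}
The lower bound uses an observation from \cite{BEGM}: suitable combinations of translates of an image change its pattern very little.
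\begin{proof}
Write $n=n_1=n_2$ and $\mX=\mX^\natural$. Let $\mT$ be the $(n+1)\times(n+1)$ matrix with ones on the two diagonals next to the main one and zeros elsewhere. The quadratic forms $\fro{\mX}^2$, $\fro{\mT\mX}^2$ and $\langle\mT\mX,\mX\rangle$ have variance $O(N)$. After division by $N$ they converge in probability to $1$, $2$ and $0$. The upper bound now follows from Theorems~\ref{thm:main} and \ref{thm:random} with $\sigma=1$ and $\delta=0.01$, using Remark~\ref{rem:models}.

For the lower bound let $\mX_t=\mX+it\,\mT\mX$ with $t>0$ small. The polynomial of $\mT\mX$ is $(z+z^{-1})P-B$, where
\[
B=z^{-1}\sum_b\mX_{0,b}w^b+z^{n+1}\sum_b\mX_{n,b}w^b .
\]
On the torus $z+z^{-1}$ is real, so the intensity changes by $2t\im(\bar PB)+O(t^2)$. At each grid point, $P$ and $B$ are complex Gaussian variables with variances $N$ and $2\sqrt N$. By the Cauchy--Schwarz inequality, $\E|PB|^2\le4N^{3/2}$. Markov's inequality shows that, with probability at least $0.99$,
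\[
\rms{\calA(\mX_t)-\calA(\mX)}\le40\,tN^{3/4}+O(t^2)\qquad(t\to0).
\]
Almost surely $\mX$ is not a multiple of its twin. For small $t$ we then have
\[
\fro{\mX}\dist(\mX_t,\mX)\ge\fro{\mX}\min_{\alpha\in\C}\fro{\mX_t-\alpha\mX}
=t\big(\fro{\mX}^2\fro{\mT\mX}^2-|\langle\mT\mX,\mX\rangle|^2\big)^{1/2}.
\]
The right side is at least $tN$ with probability tending to one. Letting $t\to0$ in \eqref{eq:Lambda} gives $\Lambda\ge N^{1/4}/40$.
\end{proof}

\section{Proof of Lemma \ref{lem:basic}}\label{app:basic}
\begin{proof}
(i) By \eqref{eq:L}, the function $\Phi=|P^\kappa|+|P^\kappa_z|+|P^\kappa_w|$ is $6L$-Lipschitz on $\D^2$. Suppose $\Phi(p)\le\tau$ for some $p\in\D^2$ and $0<\tau\le1$, and put $s=\tau/(12L)$. The set $(1-s)p+s\D^2$ lies in $\D^2$, has measure $s^4$, and satisfies $\Phi\le2\tau$ throughout. By \eqref{eq:inc}, $s^4(2\tau)^{-17/4}\le\mu$. Hence $\tau\ge cL^{-16}\mu^{-4}$.

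(ii) By symmetry it suffices to consider the first row, whose polynomial is $P(0,w)$. The polynomial $P_z(0,w)$ or its reversal has a zero $w_0\in\D$. After a flip in $w$, which preserves the norm of the row, we may assume the former. Then (i) and \eqref{eq:L} give
\[
\gamma\le|P(0,w_0)|+|P_w(0,w_0)|\le2L\|P(0,\cdot)\| .
\]

(iii) Let $\|S\|=1$ and $r=\gamma/(80L)$. Choose $p$ on the unit torus with $|S(p)|\ge1$. At the three points $p$, $p+(r,0)$ and $p+(0,r)$ we have $|S|\ge1/2$. We claim that $|P|\ge r\gamma/8$ at one of them. This is clear if $|P(p)|\ge\gamma/3$. Otherwise one partial derivative of $P$ at $p$ has modulus at least $\gamma/3$, and the corresponding increment of $P$ is at least $r\gamma/3-Lr^2\ge r\gamma/4$ in modulus. The claim follows, and \eqref{eq:L} gives $L\|PS\|\ge r\gamma/16$.
\end{proof}

\section{Auxiliary technical lemma}
The following is a standard form of Cartan's minimum modulus estimate \cite[Chapter I]{Levin}. We give the short proof for completeness.
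\begin{lemma}\label{lem:minmod}
Let $f$ be holomorphic near $\D$ with $|f|\le1$ on $\D$, and let $|t_0|\le1/4$ with $f(t_0)\neq0$. There is $s\in[1/2,3/4]$ such that $\min_{|t|=s}|f(t)|\ge|f(t_0)|^c$.
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_k$ be the zeros of $f$ in the open disc, with multiplicity. Dividing by their Blaschke product gives
\[
-\log|f|=u_0+\sum_{j=1}^ku_j,\qquad u_j(t)=\log\Big|\frac{1-\bar t_jt}{t-t_j}\Big|\quad(j\ge1),
\]
where $u_0$ is harmonic and nonnegative in the open disc. We claim that for every $j\ge0$,
\[
4\int_{1/2}^{3/4}\max_{|t|=s}u_j(t)\,ds\le c\,u_j(t_0).
\]
For $j=0$, and for $j\ge1$ with $|t_j|\ge7/8$, this follows from Harnack's inequality in $|t|<7/8$. For the remaining $j$, the value $u_j(t_0)$ is bounded below by a positive absolute constant. Also $\max_{|t|=s}u_j\le\log\big(2/\big|s-|t_j|\big|\big)$, which has a bounded integral. This proves the claim. Summing over $j$, the mean over $s$ of $\max_{|t|=s}(-\log|f|)$ is at most $-c\log|f(t_0)|$. Some $s$ does not exceed the mean.
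\end{proof}

\end{document}
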